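\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\B}{\mathbf B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The parabolic unstable obstacle problem]{On the nodal set of solutions to the parabolic unstable obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the combustion equation
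\[
u_t-\Delta u=\chi_{\{u>0\}}
\]
in any space dimension $n$. We obtain three results. For arbitrary local solutions, outside the time slices on which $u$ vanishes identically, the nodal set is smooth up to a set of parabolic Hausdorff dimension at most $n$. For solutions which increase in time at a positive rate, the whole free boundary is a $C^{1,1}$ graph, which in general is not $C^{2,\alpha}$. Finally, a local solution can vanish identically at some time without vanishing before.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size and the regularity of the nodal set of solutions to
\begin{equation}\label{eq1}
u_t-\Delta u=\chi_{\{u>0\}}\quad\text{in }\Omega\times I,
\end{equation}
where $\Omega\subset\R^n$ is a domain, $n\ge1$, and $I$ is an open interval. We also treat the two-phase version
\begin{equation}\label{eq2}
u_t-\Delta u=\chi_{\{u>0\}}-\lambda\chi_{\{u<0\}},\quad\text{where }\lambda\ge0 .
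\end{equation}
Equation \eqref{eq1} models combustion with an ignition temperature in solid and porous media \cite{NS,MW}, the ignition front being contained in $\{u=0\}$. The source has the sign opposite to that of the parabolic obstacle problem. As a result solutions are not unique, $u_t$ and $D^2u$ may be unbounded, and $u$ may vanish faster than quadratically at free boundary points.

For linear parabolic equations, nodal sets are well understood \cite{HL,Ch,HJ,HKM}. In particular, under a doubling assumption, the singular set has parabolic dimension at most $n$. This theory does not cover \eqref{eq1}, whose right hand side is not bounded by $C|u|$. The unique continuation theorems of \cite{BM,ArBa} do not cover it either, since they concern nonlinearities modelled on $|u|^{p-2}u$ with $1<p<2$.

Stationary solutions of \eqref{eq1} were studied by Monneau and Weiss \cite{MW}, who proved that the singular set has dimension at most $n-2$ if $u$ is non-degenerate of second order. The same bound holds for non-degenerate solutions of more general sublinear elliptic equations \cite{STo}. Degenerate solutions do exist \cite{AW}. The singular points where $D^2u$ is unbounded are analyzed in \cite{ASW}.

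Much less is known about the evolution problem. Gianni and Hulshof \cite{GH} treated interfaces with $u_x\ne0$ for $n=1$. In higher dimension, the best result we know is due to Allen and Bokolo-Tamba \cite{AB}: if $u_t\ge c_0>0$, then the free boundary is a graph $t=\psi(x)$ with $\psi\in C^{1,\alpha}$ for every $\alpha<1/2$. Two problems remain open: partial regularity when $u$ is not monotone, and the best H\"older exponent when it is. We solve both.

\subsection*{Main results and organization of the paper.}
Solutions are understood in the sense of distributions. They belong to $W^{2,1}_{p,\loc}$ for all $p<\infty$, so $u$ and its spatial gradient $\nabla u$ are continuous. We set
\[
Z(u)=\{u=0\},\qquad S(u)=\{u=0=|\nabla u|\},\qquad R(u)=Z(u)\setminus S(u),
\]
and write $Z_t(u),S_t(u)\subset\Omega$ for the slices at time $t$. The regular part $R(u)$ is a $C^\infty$ hypersurface (Lemma \ref{lem:reg}). The symbol $\dim_{\mathcal P}$ denotes the Hausdorff dimension for the parabolic distance $\max\{|x-x'|,|t-t'|^{1/2}\}$; thus a smooth moving interface has dimension $n+1$.

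Since $u=t^+$ solves \eqref{eq1}, we have to discard the closed set of \emph{null times}
\[
\cN(u)=\{t\in I:\ u(\cdot,t)\equiv0\text{ in }\Omega\}.
\]
We let $S^*(u)=S(u)\setminus(\Omega\times\cN(u))$. Our first theorem requires no monotonicity, non-degeneracy or boundary condition.

\begin{theorem}\label{thm:dim}
Let $u$ be a solution of \eqref{eq2}, and in particular of \eqref{eq1}. Then:
\begin{enumerate}
\item[(i)] $\dim_{\mathcal P}S^*(u)\le n$, and $S^*(u)$ is at most countable if $n=1$;
\item[(ii)] $\dim_{\cH}Z_t(u)\le n-1$ for every $t\notin\cN(u)$;
\item[(iii)] if $n\ge2$, then $\dim_{\cH}S_t(u)\le n-2$ for almost every $t\notin\cN(u)$.
\end{enumerate}
\end{theorem}

For $n\ge2$ all three bounds are attained by the planar cross-shaped stationary solution of \cite{AW}, extended trivially in the other variables. The proof needs the following unique continuation property.

\begin{theorem}\label{thm:ucp}
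Let $u$ be a solution of \eqref{eq2} and $(x_0,t_0)\in\Omega\times I$.
\begin{enumerate}
\item[(i)] If $\sup_{B_r(x_0)\times(t_0-r^2,t_0)}|u|=O(r^k)$ as $r\to0^+$ for every $k$, then $t_0\in\cN(u)$.
\item[(ii)] If $\Omega=\R^n$, $u$ is bounded and $t_0\in\cN(u)$, then $u\equiv0$ for $t\le t_0$.
\end{enumerate}
\end{theorem}

For an advancing front we can say much more.

\begin{theorem}\label{thm:mon}
Let $u$ be a solution of \eqref{eq1} with $u_t\ge c_0>0$ almost everywhere. Then $Z(u)$ is the graph $t=\psi(x)$ of a function $\psi\in C^{1,1}_{\loc}$, defined on an open subset of $\Omega$, and $\dim_{\mathcal P}S(u)\le n-1$. In every dimension there is such a solution for which $\psi\notin C^{2,\alpha}_{\loc}$ for all $\alpha>0$.
\end{theorem}

We do not know whether $\psi$ is always of class $C^2$. The $C^{1,1}$ bound may be unexpected, because $\psi$ is defined implicitly by a function whose derivatives $D^2u$ and $u_t$ can both blow up. We show that, in passing to smaller scales, the average of $D^2u$ cannot outgrow that of $u_t$. This reduces to an inequality for quadratic forms in Gaussian variables (Lemma \ref{lem:gauss}).

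Our last result shows that Theorem \ref{thm:ucp}-(ii) has no local version. It is a nonlinear counterpart of Jones' example for the heat equation \cite{Jo}.

\begin{theorem}\label{thm:ex}
There exist $\ell,t_1>0$ and a solution $u$ of \eqref{eq1} in $(-\ell,\ell)\times(-t_1,\infty)$ such that $u(0,t)<0$ for $t<0$ and $u\equiv0$ for $t\ge0$. The whole slice $(-\ell,\ell)\times\{0\}$ is contained in $\pa\{u>0\}$.
\end{theorem}

Several of our tools come from earlier work. The Gaussian monotonicity formulas go back to \cite{GK,Po,We}. The use of a whole family of Weiss-type functionals, with a transition exponent, is due to Soave and Terracini \cite{ST}. Frequency formulas at degenerate free boundary points were introduced by Varvaruca and Weiss \cite{VW}. The alternative between polynomial and homogeneous blow-ups appears in \cite{MW}, and in \cite{STo} for a functional which is monotone only after a correction, as is ours. The stratification scheme is that of \cite{Wh}. The idea of following the quadratic part of $u$ across scales is from \cite{ASW}.

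\subsection*{Structure of the paper.}
Section \ref{s:pre} collects the basic estimates. Section \ref{s:deg} deals with degenerate points and proves Theorem \ref{thm:ucp}. Theorems \ref{thm:dim}, \ref{thm:mon} and \ref{thm:ex} are proved in Sections \ref{s:blow}, \ref{s:mon} and \ref{s:ex}, respectively.

\section{Preliminaries}\label{s:pre}

We write $L=\pa_t-\Delta$ and $G(x,\tau)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$. For $X_0=(x_0,t_0)$ we let $Q_r(X_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$, and $Q_r=Q_r(0)$. The right hand side of \eqref{eq2} is denoted by $f(u)$, and
\[
F(u)=u^++\lambda u^-=uf(u)\ge0 .
\]
The first lemma is obtained by the hodograph transform, as in \cite[Section 4]{AB}.

\begin{lemma}\label{lem:reg}
Let $Lv=\theta f(v)$ in $Q_1$, where $0\le\theta\le M$, $|v|\le M$, $v(0)=0$ and $\pa_nv(0)\ge1/M$. Then, near the origin, $v_t$ is continuous and $\{v=0\}$ is a smooth graph $x_n=\phi(x',t)$. Moreover $|D^m_{x',t}\phi(0)|\le C(n,\lambda,M,m)$ for every $m$.
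\end{lemma}

\begin{proof}
By interior estimates, $\pa_nv\ge1/(2M)$ in a cylinder of controlled size. Define $z$ by $v(x',z(x',y_n,t),t)=y_n$. Then $z$ is bounded in $W^{2,1}_p$ for every $p$, and
\[
z_t-a_{ij}(\nabla z)z_{ij}=-\theta f(y_n)z_n ,
\]
with $(a_{ij})$ smooth and uniformly elliptic on the range of $\nabla z$. This equation is invariant under translations in $(x',t)$. A difference quotient of $z$ in one of these directions is bounded in $L^p$. It solves a linear equation with H\"older leading coefficients and with a drift bounded by $C(1+|D^2z|)$, which lies in every $L^p$. By the interior estimates of \cite[Chapter IV]{LSU}, the quotient is bounded in $W^{2,1}_p$ on a smaller cylinder. By induction, the same holds for all derivatives of $z$ in $(x',t)$. We conclude since $\phi=z(x',0,t)$ and $v_t=-z_t/z_n$.
\end{proof}

Next we localize. Fix a compact set $K\subset\Omega\times I$. Choose $d\in(0,1)$ and $\zeta\in C_c^\infty(\Omega\times I;[0,1])$ with $\zeta=1$ on $Q_{2d}(X_0)$ for all $X_0\in K$. The function $U=\zeta u$ satisfies
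\[
LU=f(U)+g\quad\text{in }\R^{n+1},
\]
where $g$ is bounded, compactly supported, and zero on each $Q_{2d}(X_0)$. Constants may depend on $u,K,\zeta$, but not on $X_0\in K$.

Let $d\gamma=G(y,1)\,dy$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\gamma)$. For $X_0\in K$ and $0<r\le d$ we put $w(y)=U(x_0+ry,t_0-r^2)$, $\dot w=r\pa_rw$, and
\[
h=\|w\|^2,\qquad \Phi=2r^2\!\int F(w)\,d\gamma,\qquad E=2\|\nabla w\|^2-2\Phi,\qquad W_\beta=\frac{E-\beta h}{r^{2\beta}} .
\]
These quantities are continuous in $(X_0,r)$ and locally absolutely continuous in $r$. Finally, $\omega(r)=e^{-a/r^2}$ with $a=d^2/4$.

\begin{proposition}\label{prop:weiss}
For almost every $r\in(0,d)$ and every $\beta\in\R$,
\begin{gather}
\tfrac r2h'=\langle w,\dot w\rangle=E+\Phi+O(\omega),\label{h}\\
rE'-\beta rh'-2\beta(E-\beta h)\ge\|\dot w-\beta w\|^2+2(\beta-2)\Phi-C\omega,\label{W}
\end{gather}
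with constants independent of $\beta$. In particular, for $\beta\ge2$,
\begin{equation}\label{Wmon}
r\mapsto W_\beta(X_0,r)+C\int_0^r\rho^{-2\beta-1}\omega(\rho)\,d\rho\quad\text{is non-decreasing}.
\end{equation}
\end{proposition}

\begin{proof}
Let $g_r(y)=g(x_0+ry,t_0-r^2)$. It vanishes for $|y|<2d/r$, so $\|g_r\|\le C\omega$. The equation reads
\[
\dot w=y\cdot\nabla w-2\Delta w-2r^2(f(w)+g_r),
\]
and $\langle y\cdot\nabla w-2\Delta w,\phi\rangle=2\langle\nabla w,\nabla\phi\rangle$. Testing with $w$ gives $\langle w,\dot w\rangle=E+\Phi-2r^2\langle g_r,w\rangle$, whence \eqref{h}. Moreover
\[
r(\|\nabla w\|^2)'=\|\dot w\|^2+2r^2\langle f(w)+g_r,\dot w\rangle,\qquad r\Phi'=2\Phi+2r^2\langle f(w),\dot w\rangle .
\]
Hence $rE'=2\|\dot w\|^2-4\Phi+4r^2\langle g_r,\dot w\rangle$, and the left hand side of \eqref{W} equals
\[
2\|\dot w-\beta w\|^2+2(\beta-2)\Phi+4r^2\langle g_r,\dot w-\beta w\rangle .
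\]
Young's inequality gives \eqref{W}. Its left hand side is also $r^{2\beta+1}W_\beta'$, which gives \eqref{Wmon}.
\end{proof}

Thus $W_\beta(X_0,0^+)\in[-\infty,\infty)$ exists for $\beta\ge2$. It does not depend on $\zeta$, since changing $\zeta$ changes $h$ and $E$ by exponentially small terms.

We also need the quadratic part of $u$ at scale $r$. For $X_0\in K\cap Z(u)$ and $r>0$, set $u_r(y,s)=r^{-2}U(x_0+ry,t_0+r^2s)$ and
\begin{gather*}
\B(r)=\int_{r^2}^\infty\!\!\int_{\R^n}D^2G(x,\tau)\,LU(x_0+x,t_0-\tau)\,dx\,d\tau,\\
P_r(y,s)=\tfrac12\B(r)y\cdot y+s\tr\B(r).
\end{gather*}
Let $A(r)=|\B(r)|$ be the Hilbert--Schmidt norm. Since $\int|D^2G(x,\tau)|\,dx\le C/\tau$, we have
\begin{equation}\label{log}
|\B(Rr)-\B(r)|\le C\log R\quad(R\ge1),\qquad A(r)\le C(1+|\log r|).
\end{equation}

\begin{lemma}\label{lem:poly}
The function $\Gamma_r=u_r-r^{-1}\nabla u(X_0)\cdot y-P_r$ satisfies, for all $R\ge1$ and $p<\infty$,
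\[
\sup_{Q_R}\big(|\Gamma_r|+|\nabla\Gamma_r|\big)\le CR^3,\qquad\|\Gamma_r\|_{W^{2,1}_p(Q_R)}\le C_{p,R}.
\]
\end{lemma}

\begin{proof}
Write $u_r=u'+u''$, where $u'$ and $u''$ are the heat potentials of $\chi_{\{s<-1\}}Lu_r$ and $\chi_{\{s\ge-1\}}Lu_r$. As $|Lu_r|\le C$, both $u''$ and $\nabla u''$ are bounded in $Q_{1/2}$. The function $u'$ is caloric for $s>-1$, and $D^2u'(0)=\B(r)$. Its spatial derivatives of order $m\ge3$ are bounded in $Q_{1/2}$ by $C\int_{1/2}^\infty\tau^{-m/2}d\tau$. Since $u_r(0)=0$, Taylor's formula gives $|\Gamma_r|\le C$ in $Q_{1/2}$, for every $r>0$. Now
\[
\Gamma_r(Ry,R^2s)=R^2(\Gamma_{Rr}+P_{Rr}-P_r)(y,s),
\]
so \eqref{log} yields $|\Gamma_r|\le CR^2\log(2R)$ in $Q_R$. The other bounds follow from $|L\Gamma_r|\le C$ and interior estimates.
\end{proof}

\section{Degenerate points and unique continuation}\label{s:deg}

\begin{definition}
A point $X_0$ is \emph{degenerate} if $W_2(X_0,0^+)\ge0$. In this case we set
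\[
\kappa(X_0)=\sup\{\beta\ge2:\ W_\beta(X_0,0^+)\ge0\}\in[2,\infty].
\]
\end{definition}

The function $\rho^{-2\beta-1}\omega(\rho)$ increases on $(0,r)$ if $2\beta+1\le2a/r^2$. Hence \eqref{Wmon} shows that, for $\beta\ge2$,
\begin{equation}\label{low}
W_\beta(X_0,0^+)\ge0\quad\Longrightarrow\quad E-\beta h\ge-C\omega(r)\quad\text{whenever }2\beta+1\le 2a/r^2 .
\end{equation}
In particular, $W_\beta(X_0,0^+)\ge0$ for all $2\le\beta<\kappa(X_0)$.

\begin{proposition}\label{prop:inf}
If $h(X_0,r)=O(r^k)$ for every $k$, then $X_0$ is degenerate and $\kappa(X_0)=\infty$. If $\kappa(X_0)=\infty$, then $t_0\in\cN(u)$.
\end{proposition}

\begin{proof}
The first assertion follows from $E\ge-2\Phi\ge-C\sqrt h$.

Let $\kappa(X_0)=\infty$. For small $r$ we use \eqref{low} with $\beta=a/(2r^2)$. By \eqref{h} we get $rh'\ge ar^{-2}h-C\omega$, that is
\[
\big(e^{a/2r^2}h\big)'\ge-Cr^{-1}e^{-a/2r^2}.
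\]
Integrating from $r$ to a fixed radius, we find $h\le Ce^{-d^2/8r^2}$. Therefore
\[
\int_{B_{d/2}(x_0)}u^2(x,t_0-r^2)\,dx\le Ce^{-d^2/16r^2}.
\]
So $u(\cdot,t_0)=0$ in $B_{d/2}(x_0)$. By the first assertion, we also have $\kappa(x,t_0)=\infty$ for every $x$ in this ball. Since $d$ is uniform on compact sets, $\{x:\kappa(x,t_0)=\infty\}$ is open and closed in $\Omega$. Hence it is all of $\Omega$, and $u(\cdot,t_0)\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
In case (i), splitting the integral at $|y|=r^{-1/2}$ shows that $h=O(r^k)$ for all $k$, and Proposition \ref{prop:inf} applies.

In case (ii), $u$ satisfies uniformly local $W^{2,1}_p$ bounds. So we may repeat the proof of Proposition \ref{prop:weiss} with $U=u$ and $g=0$, with center $(0,t_0+1)$, for $r\ge1$. For each $\beta\ge2$ the functional $W_\beta$ is non-decreasing and vanishes at $r=1$. Thus $E\ge\beta h$ for all $\beta\ge2$, which forces $h=0$.
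\end{proof}

When $\kappa$ is finite, the frequency $N=E/h$ is almost monotone. We need this with moving centers.

\begin{lemma}\label{lem:freq}
Let $X_0$ be degenerate with $\kappa=\kappa(X_0)<\infty$. Let $X_k\to X_0$ be degenerate points with $\kappa(X_k)\to\kappa$, and let $r_k\to0^+$. Then $m_k=h(X_k,r_k)^{1/2}$ is positive for large $k$. For every compact interval $J\subset(0,\infty)$, evaluating all quantities at $(X_k,\rho r_k)$, we have
\[
\frac h{m_k^2}\to\rho^{2\kappa}\ \text{uniformly in }J,\quad
\int_J\frac{\|\dot w-\kappa w\|^2}{m_k^2}\,d\rho\to0,\quad
\int_J\frac{\|\nabla w\|^2+\Phi}{m_k^2}\,d\rho\le C_J .
\]
\end{lemma}

\begin{proof}
Take $K$ to be a neighborhood of $X_0$, and assume $1\in J$. Fix $\beta>\kappa$. The function in \eqref{Wmon} is negative at some radius for the center $X_0$, and hence at the same radius for the centers $X_k$ with $k$ large. Therefore $E-\beta h\le-cr^{2\beta}$ at $(X_k,r)$, for all small $r$, uniformly in large $k$. On the other hand, $E-2h\ge-C\omega$ by \eqref{low}. It follows that
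\[
h\ge c'r^{2\beta},\qquad 2-C\omega/h\le N\le\beta .
\]
Likewise, if $2\le\beta'<\kappa$, then $N\ge\beta'-C\omega/h$ for large $k$ and small $r$. Since $\beta$ and $\beta'$ are arbitrary, $N(X_k,\rho r_k)\to\kappa$ uniformly in $\rho\in J$.

Now use \eqref{W} with the parameter $N(r)$. As $h$ and $\Phi$ are bounded, we get
\[
rN'\ge\frac{\|\dot w-Nw\|^2}h-C\frac\omega{h^2}.
\]
The last term tends to zero with $r$, uniformly in $k$. Integrating over $r_kJ$, we obtain $\int_Jh^{-1}\|\dot w-Nw\|^2d\rho\to0$, and the same holds with $\kappa$ in place of $N$. The three assertions now follow from the identities
\begin{gather*}
r(\log h)'=2\kappa+2\langle w,\dot w-\kappa w\rangle/h,\\
\Phi=\langle w,\dot w-Nw\rangle+O(\omega),\qquad 2\|\nabla w\|^2=Nh+2\Phi .\qedhere
\end{gather*}
\end{proof}

\section{Blow-up analysis and the Hausdorff dimension of the singular set}\label{s:blow}

For $X\in S^*(u)$ we define
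\[
\Theta(X)=\begin{cases}\exp W_2(X,0^+)\in[0,1)&\text{if $X$ is not degenerate},\\ \kappa(X)\in[2,\infty)&\text{if $X$ is degenerate}.\end{cases}
\]
This is finite by Proposition \ref{prop:inf}. Fix $X_0\in S^*(u)$ and a sequence $r_k\to0^+$, and let $K$ be a neighborhood of $X_0$. We denote by $\cY$ the set of limits $\bar Y=(\bar y,\bar s)$ of sequences $\bar Y_k=(\bar y_k,\bar s_k)$ such that, for large $k$,
\begin{equation}\label{adm}
\bar s_k\le0,\qquad X_k:=(x_0+r_k\bar y_k,t_0+r_k^2\bar s_k)\in S^*(u),\qquad\text{and }\Theta(X_k)\to\Theta(X_0).
\end{equation}
Note that $0\in\cY$. Let $\cZ_{\bar Y}=(y-\bar y)\cdot\nabla+2(s-\bar s)\pa_s$. Given numbers $m_k>0$, we consider
\[
v_k(y,s)=\frac{U(x_0+r_ky,t_0+r_k^2s)}{m_k},\qquad\theta_k=\frac{r_k^2}{m_k}.
\]
On any compact set, $Lv_k=\theta_kf(v_k)$ for large $k$. Below, $H^1$ involves both space and time derivatives.

\subsection{The blow-up alternative}

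\begin{proposition}\label{prop:alt}
After replacing $(r_k)$ by a subsequence, there are $0<m_k\le Cr_k^2(1+A(r_k))$ such that one of the following holds.
\begin{enumerate}
\item[(i)] $v_k\to P$ and $\nabla v_k\to\nabla P$ locally uniformly in $\R^{n+1}$, where $P=\frac12\B y\cdot y+s\tr\B$ for a symmetric matrix $\B\ne0$.
\item[(ii)] In $\{s<0\}$, the sequence $v_k$ is bounded in $H^1_\loc$, the sequence $\theta_kF(v_k)$ is bounded in $L^1_\loc$, and $v_k\to v\not\equiv0$ in $L^2_\loc$. Moreover, there is $\kappa\ge2$ such that
\begin{equation}\label{pinch}
\cZ_{\bar Y}v_k-\kappa v_k\to0\quad\text{in }L^2_\loc(\{s<\bar s\}),\quad\text{for every }\bar Y\in\cY .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Once the $H^1_\loc$ bound is known, it suffices to prove \eqref{pinch} with $\cZ_{\bar Y_k}$ in place of $\cZ_{\bar Y}$. For this we note that, at the center $X_k$ and radius $\rho r_k$,
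\begin{equation}\label{conv}
(\dot w-\kappa w)(y)=m_k\,(\cZ_{\bar Y_k}v_k-\kappa v_k)(\bar y_k+\rho y,\bar s_k-\rho^2).
\end{equation}

\emph{Case 1: $X_0$ is not degenerate.} If $A(r_k)\to\infty$ along a subsequence, Lemma \ref{lem:poly} gives (i) with $m_k=r_k^2A(r_k)$. Otherwise $A(r_k)$ is bounded, and we take $m_k=r_k^2$ and $\kappa=2$. By Lemma \ref{lem:poly}, $v_k$ is bounded in $W^{2,1}_{p,\loc}$. Along a subsequence, $v_k$ and $\nabla v_k$ converge locally uniformly, with a uniform polynomial bound. Thus $W_2(X_0,0^+)=\lim W_2(X_0,r_k)$ is finite, and since it is negative, $v(\cdot,-1)\not\equiv0$.

If \eqref{adm} holds, then $W_2(X_k,0^+)\to W_2(X_0,0^+)$. By \eqref{W}, for any fixed $R$ and $r$, the integrals centered at $X_k$ satisfy
\[
\limsup_{k\to\infty}\int_0^{Rr_k}\frac{\|\dot w-2w\|^2}{\rho^5}\,d\rho\le W_2(X_0,r)-W_2(X_0,0^+)+C\int_0^r\frac{\omega(\rho)}{\rho^5}\,d\rho .
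\]
Letting $r\to0^+$ and using \eqref{conv}, we get \eqref{pinch}.

\emph{Case 2: $X_0$ is degenerate.} Take $\kappa=\kappa(X_0)$ and $m_k=h(X_0,r_k)^{1/2}$. The upper bound on $m_k$ follows from Lemma \ref{lem:poly}. Lemma \ref{lem:freq} with $X_k=X_0$ bounds $v_k$, $\nabla v_k$ and $\cZ_0v_k$ in $L^2_\loc(\{s<0\})$, and hence also $\pa_sv_k$. It also bounds $\theta_kF(v_k)$ in $L^1_\loc$. So a subsequence converges in $L^2_\loc$ to some $v$. Integration by parts gives the standard inequality
\[
\int|y|^2w^2\,d\gamma\le16\|\nabla w\|^2+4n\|w\|^2 .
\]
By this and Lemma \ref{lem:freq}, the contribution of $\{|y|>R\}$ to $\int_1^2m_k^{-2}h\,d\rho$ is at most $C/R^2$. Since $\int_1^2m_k^{-2}h\,d\rho\to\int_1^2\rho^{2\kappa}d\rho$, we get $v\not\equiv0$.

Suppose now that \eqref{adm} holds. Then $X_k$ is degenerate for large $k$, and $\kappa(X_k)\to\kappa$. Let $\tilde m_k=h(X_k,r_k)^{1/2}$. By the argument just given, no subsequence of $(m_k/\tilde m_k)\,v_k(\bar Y_k+\cdot)$ tends to zero in $L^2_\loc(\{s<0\})$. Since $\bar s_k\le0$, the functions $v_k(\bar Y_k+\cdot)$ are bounded in that space. Hence $\tilde m_k\le Cm_k$. Now Lemma \ref{lem:freq} and \eqref{conv} give \eqref{pinch}.
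\end{proof}

In Case 2 the coefficients $\theta_k$ may diverge, and we have neither an equation for $v$ nor strong convergence of the gradients. The next proof uses instead the strong convergence of the derivatives in the directions provided by $\cY$.

\begin{proposition}\label{prop:split}
Along the subsequence of Proposition \ref{prop:alt}, the set $\cY$ is contained in a linear subspace of $\R^{n+1}$ of dimension at most $n-1$.
\end{proposition}

\begin{proof}
In case (i), $\cY\subset\{P=0=|\nabla P|\}=\{\B y=0,\ s\tr\B=0\}$. This subspace has dimension at most $n-1$, because $\B$ has rank at least two if $\tr\B=0$.

In case (ii), taking $\bar Y=0$ in \eqref{pinch} shows that $v(\rho y,\rho^2s)=\rho^\kappa v(y,s)$. Subtracting the relations for $0$ and $\bar Y$, we get
\[
(\bar y\cdot\nabla+2\bar s\,\pa_s)v_k\to0\quad\text{in }L^2_\loc(\{s<\bar s\}).
\]
Thus $(\bar y\cdot\nabla+2\bar s\,\pa_s)v=0$ for $s<\bar s$. By homogeneity, $(\bar y\cdot\nabla+2\rho\bar s\,\pa_s)v=0$ for $s<\rho^2\bar s$ and every $\rho>0$. Hence
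\begin{equation}\label{inv}
\bar y\cdot\nabla v=0\quad\text{and}\quad\bar s\,\pa_sv=0\qquad\text{in }\{s<0\}.
\end{equation}

Suppose that $\cY$ contains $n$ linearly independent points. Then there are a hyperplane $V\subset\R^{n+1}$ and $s_0\le0$ such that $\pa_ev_k\to0$ in $L^2_\loc(\{s<s_0\})$ for all $e\in V$. By \eqref{inv}, $v$ is invariant along the space component and along the time component of each $e\in V$. As $v$ is not constant, these components span only $V$. So either $V=\{s=0\}$ or, after a rotation in space, $V=\{y_1=0\}$. We exclude both possibilities by means of the identity
\begin{equation}\label{sq}
L(v_k^2)=2\theta_kF(v_k)-2|\nabla v_k|^2 .
\end{equation}

If $V=\{s=0\}$, then $v^2=c|s|^\kappa$ with $c>0$. But \eqref{sq} gives $\pa_s(v^2)\ge0$ for $s<s_0$, a contradiction.

If $V=\{y_1=0\}$, then $v^2=c_+(y_1^+)^{2\kappa}+c_-(y_1^-)^{2\kappa}$, and we may assume $c_+>0$. Along a subsequence, $\frac12(\pa_1v_k)^2+\theta_kF(v_k)$ converges weakly to a Radon measure $\mu$ on $\{s<s_0\}$. Multiplying the equation by $\pa_1v_k$, we have
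\[
\operatorname{div}(\pa_1v_k\nabla v_k)-\pa_1\big(\tfrac12|\nabla v_k|^2-\theta_kF(v_k)\big)=\pa_1v_k\,\pa_sv_k .
\]
All first derivatives of $v_k$ except $\pa_1v_k$ tend to zero in $L^2_\loc(\{s<s_0\})$, and $\pa_1v_k$ is bounded there. So the limit of this identity is $\pa_1\mu=0$. On the other hand, \eqref{sq} gives $\pa_{11}(v^2)\le4\mu$. We test this inequality with the translates of a non-negative bump function along the positive $y_1$-axis. The right hand side stays constant, while the left hand side diverges because $\kappa>1$. This is again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dim}}
For $X_0\in S^*(u)$ and $r,\delta>0$, let $\cY(X_0,r,\delta)$ be the set of $(y,s)\in\overline{B_1}\times[-1,0]$ such that $X=(x_0+ry,t_0+r^2s)\in S^*(u)$ and $|\Theta(X)-\Theta(X_0)|\le\delta$. Fix $\eps\in(0,1/2)$. We claim that for each $X_0\in S^*(u)$ there is $\delta>0$ with the following property:
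\begin{equation}\label{flat}
\begin{gathered}
\text{for every $r\le\delta$, the set $\cY(X_0,r,\delta)$ lies within Euclidean distance $\eps^2$}\\
\text{of a linear subspace of dimension at most $n-1$.}
\end{gathered}
\end{equation}
Otherwise we find $r_k\le\delta_k\to0$ for which this fails. We pass to a subsequence along which the closures of $\cY(X_0,r_k,\delta_k)$ converge in the Hausdorff distance, and Proposition \ref{prop:alt} holds. The limit set is contained in $\cY$, and Proposition \ref{prop:split} gives a contradiction.

A set as in \eqref{flat} contains at most $C_0\eps^{-n}$ points at mutual parabolic distance larger than $\eps$, where $C_0=C_0(n)$. Indeed, a subspace of dimension $n-1$ either lies in $\{s=0\}$, or is the orthogonal sum of a line and of an $(n-2)$-dimensional subspace of $\{s=0\}$. In the latter case we use a mesh of size $\eps^2$ along the line and of size $\eps$ in the other directions. If the subspace lies in $\{s=0\}$, or if we only count points of $\{s=0\}$, the bound improves to $C_0\eps^{1-n}$.

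Now decompose $S^*(u)$ into countably many sets $\Sigma$ with the following property: for some $\delta>0$, \eqref{flat} holds at all points of $\Sigma$, and the oscillation of $\Theta$ on $\Sigma$ is at most $\delta$. Let $\Sigma'\subset\Sigma$ have parabolic diameter at most $r\le\delta$. Consider a finite subset of $\Sigma'$ with mutual distances larger than $\eps r$. Applying \eqref{flat} at one of its latest points, we see that it has at most $C_0\eps^{-n}$ elements. Hence $\Sigma'$ is a union of at most $C_0\eps^{-n}$ sets of diameter at most $2\eps r$.

Given $\sigma>n$, choose $\eps$ so that $C_0\eps^{-n}(2\eps)^\sigma<1$. Iterating the covering, we find that each $\Sigma$ has zero $\sigma$-dimensional parabolic Hausdorff measure. Thus $\dim_{\mathcal P}S^*(u)\le n$. If $n=1$, then \eqref{flat} shows that distinct points of $\Sigma$ are at distance larger than $\delta$, so $\Sigma$ is countable. This proves (i).

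Within one time slice, the same argument with the bound $C_0\eps^{1-n}$ gives $\dim_\cH S_t(u)\le n-1$ for $t\notin\cN(u)$. Since $Z_t(u)\setminus S_t(u)$ is a hypersurface, (ii) follows.

Finally, let $\sigma>n\ge2$, and cover $S^*(u)$ by cylinders $Q_{\rho_i}(X_i)$. Then
\[
\int\sum_{i:\,|t-t_i|<\rho_i^2}\rho_i^{\sigma-2}\,dt=2\sum_i\rho_i^\sigma ,
\]
and the right hand side can be made arbitrarily small. Thus $\cH^{\sigma-2}(S_t(u))=0$ for almost every $t\notin\cN(u)$, which proves (iii).\qed

\section{Regularity of the free boundary for increasing solutions}\label{s:mon}

\subsection{An inequality for Gaussian quadratic forms}
We use a theorem of Yamazato \cite{Ya}: \emph{every self-decomposable probability law on $\R$ is unimodal}. Gamma laws are self-decomposable, and so are finite linear combinations of independent self-decomposable variables.

\begin{lemma}\label{lem:gauss}
Let $\xi$ be a standard Gaussian vector in $\R^n$, with density $\varphi$. Let $\B$ be a symmetric matrix with $|\B|=1$ and $\tr\B=0$, and let $q(\xi)=\B\xi\cdot\xi$. Then
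\[
\frac12\,\EE[q^+]<p_0:=\int_{\{q=0\}\setminus\ker\B}\frac{\varphi}{|\nabla q|}\,d\cH^{n-1}.
\]
\end{lemma}

\begin{proof}
After integrating out $\ker\B$, we may assume that $q=\sum_{j=1}^na_j\xi_j^2$ with all $a_j\ne0$, $\sum a_j=0$ and $\sum a_j^2=1$. If $n=2$, then $p_0=\infty$. Let $n\ge3$. The characteristic function $\prod(1-2ia_jt)^{-1/2}$ is integrable, so $q$ has a continuous density $p$ vanishing at infinity. By the coarea formula, $p(0)=p_0>0$; here we use that $B_\delta$ contributes $O(\delta^{n-2})$ to the integral over any level set. By Yamazato's theorem, $p$ is unimodal. Since $\EE[q^+]=\EE[q^-]$, we may replace $q$ by $-q$, and assume that $p$ is non-increasing on $[0,\infty)$.

Weighting by $\xi_j^2$ turns the $\chi^2_1$ law of $\xi_j^2$ into a $\chi_3^2$ law. Hence
\[
\EE[\xi_j^2\phi(q)]=\EE[\phi(q+2a_j\mathsf e)]
\]
for bounded $\phi$, where $\mathsf e$ is an independent exponential variable of mean one. Let $J(a)=\EE[p(-2a\mathsf e)]$. Multiplying by $a_j$ and summing, we get $xp(x)=\sum a_j\EE[p(x-2a_j\mathsf e)]$. At $x=0$ this gives $\sum a_jJ(a_j)=0$. Taking $\phi=\chi_{(0,\infty)}$ we also get
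\[
\EE[q^+]=\sum_ja_j\big(\mathbb P(q+2a_j\mathsf e>0)-\mathbb P(q>0)\big)=2\sum_ja_j^2J(a_j).
\]
Thus $\eta=J-p(0)$ satisfies $\sum a_j\eta(a_j)=0$, and we must show that $\sum a_j^2\eta(a_j)<0$.

For $a<0$ we have $\eta(a)<0$. By unimodality, there is $b\ge0$ such that $p(-x)-p(0)$ is non-negative on $[0,b]$ and negative on $(b,\infty)$. Therefore, for $a>0$, the function
\[
2a\,e^{b/2a}\,\eta(a)=\int_0^\infty\big(p(-x)-p(0)\big)e^{(b-x)/2a}\,dx
\]
is decreasing in $a$, and negative for large $a$. So there is $a_*\ge0$ with $\eta\ge0$ on $(0,a_*)$ and $\eta\le0$ on $(a_*,\infty)$. Consequently $a(a-a_*)\eta(a)\le0$ for all $a$, with strict inequality for $a<0$. Some $a_j$ is negative, and so
\[
\sum_ja_j^2\eta(a_j)=\sum_ja_j(a_j-a_*)\eta(a_j)<0 .\qedhere
\]
\end{proof}

\subsection{Comparison between the Hessian and the time derivative}
In the rest of this section $u$ solves \eqref{eq1} and $u_t\ge c_0>0$. Then $Z(u)$ is the graph of a continuous function $\psi$ on an open set. The measure
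\[
\nu=\pa_t\chi_{\{u>0\}}=Lu_t\ge0
\]
is the image of the Lebesgue measure under $x\mapsto(x,\psi(x))$. By Lemma \ref{lem:reg}, on $R(u)$ it equals $u_t|\nabla u|^{-1}\,d\cH^{n-1}dt$. For $X_0\in K\cap Z(u)$ and $r\le d$, we define
\[
T(r)=\int_{\{t<t_0-r^2\}}\zeta\,G(x-x_0,t_0-t)\,d\nu\ge0 .
\]
This is non-increasing in $r$, and
\begin{equation}\label{trace}
|\tr\B(r)-T(r)|\le C .
\end{equation}
To see this, note that $LU-\zeta\chi_{\{u>0\}}$ is bounded, compactly supported and zero on $Q_{2d}(X_0)$. So it contributes $O(1)$ to $\B(r)$. In the remaining term we use $\Delta G=\pa_\tau G$ and integrate by parts in time; the boundary term and the term containing $\zeta_t$ are bounded.

The function $\pa_s\Gamma_r=\pa_su_r-\tr\B(r)$ is supercaloric in $Q_{2d/r}$, and is locally bounded in $L^2$ by Lemma \ref{lem:poly}. Hence it is locally bounded from below, and by \eqref{trace}
\begin{equation}\label{ut}
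\pa_su_r\ge\max\{c_0,\,T(r)-C_R\}\quad\text{in }Q_R,\qquad\text{if $R\ge1$ and }Rr\le d .
\end{equation}
We set $r_j=de^{-j/2}$, $A_j=A(r_j)$ and $T_j=T(r_j)$. By \eqref{log}, $|A_{j+1}-A_j|\le C$.

\begin{lemma}\label{lem:step}
There is an integer $M\ge1$ with the following property. If $X_0\in K\cap Z(u)$, $j\ge M$, and
\[
A_j\ge M(1+T_j),\qquad|\nabla u(X_0)|\le r_j(1+A_j)/M,
\]
then
\[
\frac{A_{j+1}-A_j}{A_j}\le\frac{T_{j+1}-T_j}{\phi_M(T_j)},\qquad\text{where }\phi_M(T)=\max\{c_0,T-M\}.
\]
\end{lemma}

\begin{proof}
Suppose not, and take for each $M=k$ a center and an index $j=j_k\ge k$ violating the statement. Then $A_j\to\infty$. Along a subsequence $\B(r_j)/A_j\to\B$, where $|\B|=1$ and, by \eqref{trace}, $\tr\B=0$. By Lemma \ref{lem:poly}, $v_k=u_{r_j}/A_j$ converges to $P=\frac12\B y\cdot y$ locally uniformly, together with the gradients. Let $q$ and $p_0$ be as in Lemma \ref{lem:gauss}.

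The increment
\[
\B(r_{j+1})-\B(r_j)=\int_{1/e}^1\int_{\R^n}D^2G(y,\tau)\,Lu_{r_j}(y,-\tau)\,dy\,d\tau
\]
is bounded. Hence $A_{j+1}-A_j$ equals its scalar product with $\B$, up to $o(1)$. With $y=\sqrt{2\tau}\,\xi$ we have $\B:D^2G=q(\xi)G/(2\tau)$. Moreover $Lu_{r_j}$ is bounded, and takes values in $[0,1]$ on $Q_{2d/r_j}$. Therefore
\[
\limsup_{k\to\infty}\,(A_{j+1}-A_j)\le\tfrac12\,\EE[q^+].
\]

Next, we rescale the integral defining $T$ and keep only the regular part of $\nu$. For fixed $R$ and large $k$, \eqref{ut} gives
\[
T_{j+1}-T_j\ge\frac{\phi_k(T_j)}{A_j}\int_{1/e}^1\int_{B_R\cap\{v_k(\cdot,-\tau)=0,\ \nabla v_k(\cdot,-\tau)\ne0\}}\frac{G(y,\tau)}{|\nabla v_k|}\,d\cH^{n-1}d\tau .
\]
Away from $\ker\B$, the zero sets of $v_k(\cdot,-\tau)$ converge in $C^1$ to $\{P=0\}$. We apply Fatou's lemma and let $R\to\infty$. Since $P(y)=\tau q(\xi)$, we obtain
\[
\liminf_{k\to\infty}\frac{A_j(T_{j+1}-T_j)}{\phi_k(T_j)}\ge\int_{1/e}^1\frac{p_0}\tau\,d\tau=p_0 .
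\]
By Lemma \ref{lem:gauss}, the desired inequality holds for large $k$, a contradiction.
\end{proof}

Fix $M$ as in the lemma. For $X_0\in K\cap Z(u)$, let $j_*$ be the first $j\ge M$ such that
\[
|\nabla u(X_0)|>r_j(1+A_j)/M .
\]
At singular points $j_*=\infty$, while at regular points $j_*$ is finite by \eqref{log}.

\begin{proposition}\label{prop:key}
There is $c>0$, independent of $X_0\in K\cap Z(u)$, such that
\[
\pa_su_{r_j}\ge c(1+A_j)\quad\text{in }Q_1,\qquad\text{for every integer $j$ with }M\le j\le j_* .
\]
\end{proposition}

\begin{proof}
Let $\Lambda(T)=\int_0^Td\tau/\phi_M(\tau)=\log(1+T)+O(1)$, and let $\ell_j=\log(1+A_j)-\Lambda(T_j)$. Clearly $\ell_M\le C$. Let $M\le j<j_*$.

If $A_j<M(1+T_j)$, then $\ell_{j+1}\le C$, because $A_{j+1}\le A_j+C$ and $T_{j+1}\ge T_j$. Otherwise Lemma \ref{lem:step} applies. Since $\phi_M$ is $1$-Lipschitz,
\[
\Lambda(T_{j+1})-\Lambda(T_j)\ge\log\Big(1+\frac{T_{j+1}-T_j}{\phi_M(T_j)}\Big)\ge\log\max\Big\{1,\frac{A_{j+1}}{A_j}\Big\}\ge\log\frac{1+A_{j+1}}{1+A_j},
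\]
that is, $\ell_{j+1}\le\ell_j$. Hence $\ell_j\le C$, and so $1+A_j\le C(1+T_j)$, for all $M\le j\le j_*$. We conclude by \eqref{ut}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mon}}
\emph{Step 1 - Regular points.} Let $X_0\in K\cap R(u)$, $r=r_{j_*}$ and $v=u_r/(1+A(r))$. We have $|\nabla v(0)|\ge1/M$. Also $|\nabla v(0)|\le C$: this follows from the minimality of $j_*$ if $j_*>M$, and from the boundedness of $\nabla u$ on $K$ if $j_*=M$. So $|v|\le C$ in $Q_1$ by Lemma \ref{lem:poly}, and $\pa_sv\ge c$ by Proposition \ref{prop:key}.

After a rotation, Lemma \ref{lem:reg} represents $\{v=0\}$ near the origin as $y_n=\phi(y',s)$. The first and second derivatives of $\phi$ at $0$ are bounded, and $|\phi_s(0)|=\pa_sv(0)/|\nabla v(0)|\ge c'$. The same set is the graph $s=r^{-2}(\psi(x_0+ry)-t_0)$. By the implicit function theorem, $\psi$ is smooth near $x_0$ and $|D^2\psi(x_0)|\le C$.

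\emph{Step 2 - Singular points.} Let $X_0\in K\cap S(u)$, $j\ge M$ and $v=u_{r_j}/(1+A_j)$. Then $v(0)=0=|\nabla v(0)|$, and $|v(y,0)|\le C|y|^{3/2}$ in $B_1$ by Lemma \ref{lem:poly}. Since $\pa_sv\ge c$ in $Q_1$, there is a uniform $\eps_0>0$ such that $v(y,\cdot)$ has a zero in $(-1,1)$ whenever $|y|\le\eps_0$. Thus $|\psi(x)-t_0|\le r_j^2$ for $|x-x_0|\le\eps_0r_j$. As $j\ge M$ is arbitrary, $|\psi(x)-\psi(x_0)|\le C|x-x_0|^2$ near $x_0$.

Steps 1 and 2 show that
\[
\limsup_{z\to0}\frac{|\psi(x+z)+\psi(x-z)-2\psi(x)|}{|z|^2}\le C
\]
at \emph{every} point $x$ of a compact ball in the domain of $\psi$. By Schwarz's convexity criterion, applied on lines, the continuous functions $C|x|^2\pm\psi$ are convex there. Hence $\psi\in C^{1,1}_\loc$.

\emph{Step 3 - The singular set.} There are no null times: before such a time, $u$ would be negative and caloric, against the strong maximum principle. So $S(u)=S^*(u)$. At a singular point, Proposition \ref{prop:key} and \eqref{log} give $\pa_su_r\ge c(1+A(r))$ in $Q_1$ for all small $r$. Therefore the functions $v_k$ of Proposition \ref{prop:alt} satisfy $\pa_sv_k\ge c'$ in $Q_1$. In case (i) this gives $\tr\B>0$, and in case (ii) it gives $\pa_sv\not\equiv0$. Either way $\cY\subset\{s=0\}$, where in case (ii) we use \eqref{inv}. So the subspaces in \eqref{flat} can be taken in $\{s=0\}$. The covering argument, with the bound $C_0\eps^{1-n}$, yields $\dim_{\mathcal P}S(u)\le n-1$.

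\emph{Step 4 - Failure of $C^{2,\alpha}$ regularity.} It suffices to treat $n=1$. We use a variant of the example with unbounded $u_t$ given in \cite{AB}. On $(-1,1)\times(0,\infty)$, solve $Lu^\eps=\min\{(u^\eps)^+/\eps,1\}$ with data $\frac12x^2+t-1$ on the parabolic boundary. The function $u^\eps$ is even in $x$ and equals $\frac12x^2+t-1$ for $t\le1/2$. By comparison, $\pa_tu^\eps\ge1$. As $\eps\downarrow0$, $u^\eps$ increases to a solution $u$ of \eqref{eq1} with the same properties. By symmetry, $X_0=(0,t_0)$ with $t_0=\psi(0)$ is singular. Assume that $\psi\in C^{2,\alpha}$ near $0$ for some $\alpha\in(0,1)$.

We first show that $T(r)\to\infty$ as $r\to0^+$. Otherwise $A(r)$ is bounded by \eqref{trace}, and $-C\tau\le u(0,t_0-\tau)<0$ by Lemma \ref{lem:poly}. Since $u_{xx}=u_t\ge1$ in $\{u<0\}$, the function $u(\cdot,t_0-\tau)$ has a zero in $(0,C\sqrt\tau\,]$ for small $\tau$. Hence $\psi''(0)<0$. But then
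\[
T(0^+)\ge\int_{-\delta}^\delta G(x,t_0-\psi(x))\,dx\ge c\int_{-\delta}^\delta\frac{dx}{|x|}=\infty,
\]
a contradiction.

Thus $A(r)\to\infty$ and $u_r/A(r)\to\frac12y^2+s$. It follows that $\psi(x)=t_0-\frac12x^2+O(|x|^{2+\alpha})$. So $w=U(r\,\cdot,t_0-r^2)$ is negative in an interval $J_r$ and vanishes at its endpoints, which are $\pm\sqrt2+O(r^\alpha)$. The first Dirichlet eigenvalue of $-\pa_y^2+\frac y2\pa_y$ on $(-\sqrt2,\sqrt2)$ is $1$, with eigenfunction $2-y^2$. Therefore $h^-(r)=\int_{J_r}w^2d\gamma$ satisfies
\[
r(h^-)'=4\int_{J_r}|\pa_yw|^2\,d\gamma\ge(4-Cr^\alpha)h^- .
\]
This gives $h^-(r)\le Cr^4$ for small $r$. However, $h^-(r)\ge cr^4A(r)^2$ and $A(r)\to\infty$, a contradiction.\qed

\section{Construction of a solution with a null time in one dimension}\label{s:ex}

We use the Appell transform, as in Escauriaza's example for the heat equation in cones (see \cite{LS}). For $t<0$ we set
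\begin{equation}\label{appell}
y=\frac x{|t|},\qquad s=\frac1{|t|},\qquad u(x,t)=s^{1/2}e^{y^2/4s}\,v(y,s).
\end{equation}
A direct computation shows that \eqref{eq1} becomes
\begin{equation}\label{veq}
v_s-v_{yy}=b\,\chi_{\{v>0\}},\qquad b(y,s)=s^{-5/2}e^{-y^2/4s}.
\end{equation}
We construct a solution close to $-e^{-s}|\cos y|$, in which each corner is replaced by a thin positive layer. We proceed from one layer to the next in the $y$-direction, using holomorphic functions.

\begin{lemma}\label{lem:ck}
There are absolute constants $R\ge10$ and $C$ with the following property. Let $\sigma,\phi_0,\phi_1$ be bounded holomorphic functions on $\{|s-s_0|<R\}$, with $|\sigma-y_0|\le1$. Let $b_0$ be bounded and holomorphic on $\{|y-y_0|<R,\ |s-s_0|<R\}$. Then the problem
\[
v_s-v_{yy}=b_0,\qquad v=\phi_0\ \text{ and }\ v_y=\phi_1\ \text{ on }y=\sigma(s),
\]
has a unique holomorphic solution on $\{|y-y_0|<8,\ |s-s_0|<1\}$. It satisfies
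\[
|v|\le C(\sup|\phi_0|+\sup|\phi_1|+\sup|b_0|).
\]
\end{lemma}

\begin{proof}
Let $\Lambda\ge10$ and $R=2\Lambda^2$. In the variables $y=\sigma(s)+\Lambda z$, $s=s_0+\Lambda^2\tau$, the equation reads
\[
v_{zz}=v_\tau-\Lambda\sigma'v_z-\Lambda^2b_0,
\]
and $|\Lambda\sigma'|\le1$ for $|\tau|<1$. The linear Cauchy--Kovalevskaya theorem \cite[Section 9.4]{Ho} gives a unique solution on $\{|z|,|\tau|<\rho_0\}$, bounded by a constant times the data. The radius $\rho_0\in(0,1)$ depends only on the bound for the coefficients in the unit polydisc, so it is an absolute constant. Take $\Lambda=10/\rho_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $y_j=(j+\frac12)\pi$ and $c_j(y,s)=e^{-s}\sin(y-y_j)$, so that $c_{j+1}=-c_j$. For a constant $M\ge4R$ and real $j\ge0$, let
\[
\Sigma_j=\{s\in\mathbb C:\ \re s-|\operatorname{Im}s|>M(j+R)\}.
\]
The disc of radius $R$ about any point of $\Sigma_{j+1/2}$ is contained in $\Sigma_j$. If $M$ is large, then on $\{|y-y_j|<R\}\times\Sigma_j$ we have $|y|\le4\re s/M$, and hence
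\begin{equation}\label{b}
|b|\ge|e^{-s/4}|,\qquad|\pa_y\log b|+|\pa_s\log b|\le1 .
\end{equation}

Starting from $v_0=c_0=-e^{-s}\cos y$, we construct holomorphic solutions $v_j$ of the heat equation, real for real arguments, such that
\begin{equation}\label{ind}
|v_j-c_j|\le C_1^{\,j}\,|e^{-3s/2}|\quad\text{on }\{|y-y_{j-1}|<8\}\times\Sigma_j .
\end{equation}
The constant $C_1\ge1$ will be absolute. We then take $M$ large, and in particular $M\ge4\log C_1$, so that $C_1^{\,j}\le|e^{s/4}|$ on $\Sigma_j$. For such $M$, all constants in Steps 1--3 are absolute. Suppose that $v_j$ has been constructed.

\emph{Step 1 - The left edge of the layer.} By \eqref{ind} and Rouch\'e's theorem, $v_j(\cdot,s)$ has a unique zero $\sigma_j(s)$ in $\{|y-y_j|<1/2\}$. It is holomorphic in $\Sigma_j$, and $\sigma_j-y_j=O(|e^{-s/4}|)$. With $z=y-\sigma_j(s)$ and $\alpha=\pa_yv_j(\sigma_j,s)$, we have
\[
\alpha=e^{-s}\big(1+O(|e^{-s/4}|)\big),\qquad v_j=\alpha z\,(1+O(z))\quad\text{for }|z|\le1 .
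\]

\emph{Step 2 - The layer.} Let $q_j$ solve $\pa_sq_j-\pa_y^2q_j=b$ with zero Cauchy data on $y=\sigma_j(s)$. By uniqueness, the local solutions given by Lemma \ref{lem:ck} patch together on $\{|y-y_j|<8\}\times\Sigma_{j+1/2}$. Put $b_*=b(\sigma_j(s),s)$. Then $|q_j|\le C|b_*|$ by \eqref{b}, and $\pa_y^2q_j=-b_*$ on the curve. So $\tilde v_j=v_j+q_j$ satisfies
\[
\tilde v_j=z\Big(\alpha-\tfrac12b_*z+O(|\alpha z|+|b_*z^2|)\Big),\qquad\text{where }|\alpha/b_*|\le C|e^{-3s/4}| .
\]
By Rouch\'e's theorem, $\tilde v_j$ has exactly one further zero $z=\delta(s)$ in a small disc of fixed radius. It is holomorphic in $s$, and
\[
\delta=\frac{2\alpha}{b_*}\big(1+O(|\alpha/b_*|)\big),\qquad\pa_y\tilde v_j(\sigma_j+\delta,s)=-\alpha+O(|\alpha\delta|).
\]
We set $\tilde\sigma_j=\sigma_j+\delta$.

\emph{Step 3 - The next negative region.} Let $v_{j+1}$ be the solution of the heat equation having the same Cauchy data as $\tilde v_j$ on $y=\tilde\sigma_j(s)$. On this curve, $v_j=O(|\alpha\delta|)$ and $\pa_yv_j=\alpha+O(|\alpha\delta|)$. So the Cauchy data of $v_{j+1}+v_j$ are $O(|\alpha\delta|)=O(|e^{-3s/2}|)$. Consequently, those of
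\[
v_{j+1}-c_{j+1}=(v_{j+1}+v_j)-(v_j-c_j)
\]
are $O(C_1^{\,j}|e^{-3s/2}|)$. Lemma \ref{lem:ck} gives $|v_{j+1}-c_{j+1}|\le C_2C_1^{\,j}|e^{-3s/2}|$ on $\{|y-y_j|<8\}\times\Sigma_{j+1}$, with an absolute constant $C_2\ge1$. The choice $C_1=C_2$ closes the induction. By uniqueness, all these functions are real for real arguments.

\emph{Step 4 - Conclusion.} Let $\tilde\sigma_{-1}=0$. For real $s\in\Sigma_{j+1}$, define
\[
v=v_j\ \text{ for }\tilde\sigma_{j-1}\le y\le\sigma_j,\qquad v=\tilde v_j\ \text{ for }\sigma_j\le y\le\tilde\sigma_j ,
\]
and extend $v$ evenly in $y$. Here $\alpha,\delta>0$, and $\tilde v_j>0$ between $\sigma_j$ and $\tilde\sigma_j$. The function $e^sv_j$ is $C^1$-close to $\sin(y-y_j)$ and vanishes at $\sigma_j$ and, if $j\ge1$, at $\tilde\sigma_{j-1}$. So it is negative between these points. Since the Cauchy data match, $v$ is a $C^1$ solution of \eqref{veq}, and $|v|\le Ce^{-s}$.

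If $s>s_1:=2M(R+2)$ and $j=\lfloor s/2M\rfloor$, then $s\in\Sigma_{j+1}$ and $\sigma_j(s)>s/M$. Thus $v$ is defined in $\{s>s_1,\ |y|<s/M\}$. Formula \eqref{appell} now gives a solution $u$ of \eqref{eq1} for $|x|<\ell:=1/M$ and $-t_1<t<0$, where $t_1=1/s_1$. It satisfies $u(0,t)<0$ and
\[
|u|\le C|t|^{-1/2}e^{-1/(2|t|)} .
\]
Extended by zero for $t\ge0$, it is continuous, and hence a distributional solution across $t=0$. For $t<0$ it is positive at some point within distance $|t|$ of each $x=\pm y_j|t|$ with $|x|<\ell-|t|$. Therefore every point of $(-\ell,\ell)\times\{0\}$ belongs to $\pa\{u>0\}$.
\end{proof}

\end{document}
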